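\documentclass{amsproc}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[The Kirchhoff equation below $H^{3/2}$]
{Existence and Nonuniqueness for the Kirchhoff Equation below $H^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35L72; Secondary 35A02, 35L90}
\keywords{Kirchhoff equation, Cauchy problem, nonuniqueness, Hadamard instability}

\begin{abstract}
We prove that $H^{3/2}\times H^{1/2}$ is the exact Sobolev threshold for the
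well-posedness of the Kirchhoff equation on bounded domains. For every
nonconstant smooth nonlinearity with a positive lower bound, there are data
with uncountably many global solutions, all continuous in
$H^s\times H^{s-1}$ for every $s<3/2$. We also prove that local solutions
exist for all data as soon as $s\ge 5/4$.
\end{abstract}

\maketitle

\section{Introduction}

The equation
\begin{equation}\label{K}
\D_t^2u=m\Big(\int_\Omega|\nabla u|^2\,dx\Big)\Delta u ,
\end{equation}
with $m(\sigma)=1+\sigma$, was proposed by Kirchhoff (\cite{K}) to describe
the vibrations of a string whose tension depends on its length. The study
of its Cauchy problem goes back to Bernstein (\cite{Be}). By the works of
Dickey (\cite{Di}) and Arosio--Panizzi (\cite{AP}), this problem is locally
well posed in $H^s\times H^{s-1}$ for $s\ge3/2$. At this regularity the
coefficient of $\Delta u$ is a Lipschitz function of time, so that the
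linear hyperbolic theory applies.

The equation and its conserved energy make sense as soon as $s\ge1$. Whether
it is well posed for $1\le s<3/2$ is a known open question (see
\cite[Section 1.3]{BH}, \cite{BGGH}, \cite{GG3}). In this range, Ghisi and
Gobbino (\cite{GG2}) have constructed global solutions for a class of data
with very large spectral gaps. To our knowledge there is no existence theorem
for general data, and no example of ill-posedness. The known negative results
concern other situations: loss of derivatives when $m$ is not Lipschitz
(\cite{GG1}), and blow up with an external force for a specially designed
$m$ (\cite{GG4}). Pohozaev's nonlinearity $m=(a+b\sigma)^{-2}$ (\cite{Po})
has infinitely many conservation laws and a theory of its own (see
\cite{BM}, \cite{CKV}, \cite{BHMP}).

In this paper $m$ is any smooth function with $\inf m>0$, and we prove two
results. The first one answers the question above in the negative, in the
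whole range (Theorem \ref{thB}):
\begin{enumerate}
\item[] {\sl if $m$ is not constant and $\Omega$ is a bounded domain or a
closed manifold, there are data for which \eqref{K} has uncountably many
global solutions. They all conserve the energy and are continuous with values
in $H^s\times H^{s-1}$ for every $s<3/2$.}
\end{enumerate}
For $m=1+\sigma$ these data are dense, and in particular they can be
arbitrarily small. The second result shows that existence survives the loss
of uniqueness (Theorem \ref{thA}):
\begin{enumerate}
\item[] {\sl on any domain, and for all data in $H^s\times H^{s-1}$ with
$s\ge5/4$, the equation \eqref{K} has a local solution in the same space.}
\end{enumerate}
We leave open the existence for general data when $1\le s<5/4$, and
uniqueness when $\Omega=\RR^d$.

\medbreak

Our construction has an analogue in M\'etivier's analysis of Hadamard's instabilities
(\cite{Me}). For nonhyperbolic systems, he constructs exact solutions in which
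an oscillation of frequency $k$, whose initial size is an arbitrary negative
power of $k$, is amplified in a time which tends to $0$ as $k\to\infty$. He
also shows that a solution which remains regular must have the unstable part
of its data tied to the other part. The equation \eqref{K} is hyperbolic, but
a similar mechanism appears once it is linearized at a rough solution.
A mode of frequency $k$ and small energy $\eps$ amplifies some neighboring
modes by parametric resonance, at a rate $\mu\sim\eps k$. (For the
instability of simple modes, see e.g. \cite{CW}.) On bounded sets of
$H^s\times H^{s-1}$, these rates are unbounded exactly when $s<3/2$.

At a single frequency this gives only a lack of uniform continuity. To reach
nonuniqueness we place one unstable pair of modes near each frequency of a
lacunary sequence $k_n$, and we tune the data so that all the pairs follow
their stable directions. If the pair $n+1$ leaves its stable direction, the
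average of the coefficient in \eqref{K} changes by an amount of order
$\eps_{n+1}^2$. The main point is that this perturbation has a {\sl sign}: it
is proportional to the square of the Wronskian of the pair. Hence it cannot
be cancelled by the subsequent motion of that pair, which we do not control,
and it drives the pair $n$ away from its own stable direction. Thus a
perturbation placed at arbitrarily high frequency comes down to any given pair
in a time which is bounded independently of its origin.

This is the scenario of finite predictability proposed by Lorenz (\cite{Lo})
for flows with many scales. In fluid mechanics, nonuniqueness has been derived
from instability in \cite{Vi}, and from the action of high frequencies on
lacunary lower ones in \cite{CP}.

\medbreak

Section 2 contains an identity for the energy of the high frequencies and the
existence theorem. In Section 3 we state the nonuniqueness theorem and reduce
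it to a property of solutions with finitely many modes. This property is
proved in Section 5, using the averaged equations derived in Section 4.


\section{Solvability for $s\ge 5/4$}

Let $A\ge0$ be a self-adjoint operator in a real Hilbert space with norm
$|\cdot|$, and let $\cH^s=D(A^{s/2})\times D(A^{(s-1)/2})$ for $s\ge1$. We
consider
\begin{equation}\label{CP}
\ddot u+m(|A^{1/2}u|^2)Au=0,\qquad (u,\dot u)_{|t=0}=(u_0,u_1).
\end{equation}
A {\sl solution in $\cH^s$} is a function $u$ such that $(u,\dot u)$ is
continuous with values in $\cH^s$ and the equation holds in the dual of
$D(A^{1/2})$. The following assumption is in force in the whole paper.

\begin{assumption}
The function $m$ is $C^\infty$ on $[0,+\infty[$ and $\inf m>0$.
\end{assumption}

We set
$$
\psi=m^{-1/2},\qquad M(\sigma)=\int_0^\sigma m .
$$
The energy is $|\dot u|^2+M(|A^{1/2}u|^2)$.

\begin{theorem}\label{thA}
Let $s\ge5/4$ and $(u_0,u_1)\in\cH^s$. Then \eqref{CP} has a solution in
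$\cH^s$, with constant energy, on $[-T,T]$, where
$$
T=c_*\big(|A^{5/8}u_0|^2+|A^{1/8}u_1|^2\big)^{-2}
$$
and $c_*>0$ depends only on $m$ and on a bound for the energy.
\end{theorem}

By the spectral theorem we can assume that $A^{1/2}$ is the multiplication by
a function $k\ge0$ in an $L^2$ space. We call {\sl modes} the points of the
underlying measure space and we write integrals as sums. With $x=ku$ and
$y=\dot u$, the equation reads
\begin{equation}\label{xy}
\dot x=ky,\qquad \dot y=-k\,c(t)\,x,\qquad c=m\Big(\sum x^2\Big).
\end{equation}
We put $e=x^2+y^2$. When $k$ is bounded on the support of the data,
\eqref{xy} is an ordinary differential equation. The energy is conserved and
controls $\sum e$, so the solution is global. Moreover $|\dot e|\le Cke$ for
each mode. Here and below, constants may depend on $m$ and on a bound for the
energy.

For such a solution and for $\lambda>0$, introduce
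\begin{equation}\label{split}
\sigma=\sum_{k\le\lambda}x^2,\quad X=\sum_{k>\lambda}x^2,\quad
Y=\sum_{k>\lambda}y^2,\quad E=Y+M(\sigma+X)-M(\sigma).
\end{equation}
The energy $E$ of the high frequencies is comparable to $X+Y$. Labelling two
modes by their frequencies $k$ and $l$, we also define
\begin{equation}\label{Q}
\begin{aligned}
Q&=\sum_{l\le\lambda<k}
\frac{2kl\,x_ky_kx_ly_l-l^2(x_k^2y_l^2+x_l^2y_k^2)}{k^2-l^2},\\
|Q|&\le Q^\sharp:=\sum_{l\le\lambda<k}\frac{l}{k-l}\,e_ke_l .
\end{aligned}
\end{equation}
If $Q^\sharp$ is finite at $t=0$, the sums converge locally uniformly in time.

\begin{lemma}\label{lemid}
Let $\Gamma=-\psi''/\psi^3$. With $m$, $\psi$, $\Gamma$ and their derivatives
evaluated at $\sigma$, one has
\begin{align}
c-m&=\frac{m'}{2m}\big(E-(Y-cX)\big)+\Gamma X^2+O(X^3),\label{id1}\\
\frac{d}{dt}(\psi E)&=\dot\sigma\big(\psi'\,(Y-cX)+\psi\Gamma X^2+O(X^3)\big).
\label{id2}
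\end{align}
If $Q^\sharp$ is finite, then
\begin{equation}\label{id3}
\Big|\frac{d}{dt}(\psi E-\psi'Q)\Big|\le C|\dot\sigma|\,(X^2+Q^\sharp).
\end{equation}
\end{lemma}

\begin{proof}
By Taylor's formula,
$$
c-m=m'X+\tfrac12m''X^2+O(X^3),\quad
E-(Y-cX)=2mX+\tfrac32m'X^2+O(X^3).
$$
This gives \eqref{id1}, since $\Gamma=m''/2-3m'^2/(4m)$. From
$\dot Y=-c\dot X$ we get $\dot E=(c-m)\dot\sigma$. Together with
$\psi'=-\psi m'/(2m)$ and \eqref{id1}, this implies \eqref{id2}.

Let $p_k=x_ky_k$ and $v_k=y_k^2-cx_k^2$. Then
$$
\frac{d}{dt}(p_kp_l)=kv_kp_l+lv_lp_k,\qquad
\frac{d}{dt}(x_k^2y_l^2+x_l^2y_k^2)=2kp_kv_l+2lp_lv_k .
$$
Hence the derivative of the general term of $Q$ is $2lp_lv_k$, and
$\dot Q=(Y-cX)\dot\sigma$ exactly. With \eqref{id2}, this proves \eqref{id3}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thA}$]
By time reversal it is enough to consider $t\ge0$.

{\bf a)} We first consider solutions with bounded frequencies. For
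$\alpha\ge1/2$ and $\Lambda>0$, let
$$
W_\alpha=\sum k^\alpha e,\qquad W=W_{1/2},\qquad
S_\Lambda=\sum_{k>\Lambda}k^\alpha e .
$$
We integrate the quantities \eqref{split}, \eqref{Q} with respect to
$\lambda^{\alpha-1}d\lambda$ on $[\Lambda,\infty[$. First,
$$
C^{-1}S_{2\Lambda}\le\int_\Lambda^\infty\psi E\,\lambda^{\alpha-1}d\lambda
\le CS_\Lambda .
$$
For $\gamma>0$ and $l<k$, one has
$\int_l^k\lambda^{\gamma-1}d\lambda\le C_\gamma k^{\gamma-1}(k-l)$ and
$l\le (kl)^{1/2}$. Therefore
$$
\int_\Lambda^\infty Q^\sharp\lambda^{\alpha-1}d\lambda
\le C\Lambda^{-1/2}WS_\Lambda,\qquad
\int_\Lambda^\infty Q^\sharp\lambda^{\alpha-1/2}d\lambda\le CWS_\Lambda .
$$
In particular $Q^\sharp$ is finite for almost every $\lambda$. Finally,
$|\dot\sigma|\le\lambda^{1/2}W$ and $X\le\lambda^{-1/2}W$, so that
$|\dot\sigma|X^2\le W^2X$. Thus \eqref{id3} implies
\begin{equation}\label{apriori}
\begin{aligned}
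S_{2\Lambda}(t)\le CS_\Lambda(0)
&+C\Lambda^{-1/2}\big((WS_\Lambda)(t)+(WS_\Lambda)(0)\big)\\
&+C\int_0^tW^2S_\Lambda\,dt'.
\end{aligned}
\end{equation}
The inequality $|\dot e|\le Cke$, used for $k\le2\Lambda$, gives
\begin{equation}\label{lowfreq}
W_\alpha(t)\le e^{C\Lambda t}W_\alpha(0)+S_{2\Lambda}(t).
\end{equation}

\medbreak
{\bf b)} Take $\alpha=1/2$, a number $W_0\ge W(0)$, and $\Lambda=K^4W_0^2$
with $K\ge2$. If $W\le KW_0$ on $[0,t]$ and $t\le1/\Lambda$, then
\eqref{apriori} and \eqref{lowfreq} give $W(t)\le C_1W_0$, with $C_1$
independent of $K$. We fix $K>C_1$. By continuity, $W\le KW_0$ up to the time
$T=K^{-4}W_0^{-2}$.

Next take $\alpha=2s-2$. For $\Lambda$ large enough, the term
$\Lambda^{-1/2}(WS_\Lambda)(t)$ is absorbed by $W_\alpha(t)$. Gronwall's lemma
then bounds $W_\alpha$ on $[0,T]$ in terms of $W_0$ and $W_\alpha(0)$.

\medbreak
{\bf c)} Let $u^N$ be the solution whose data are $(u_0,u_1)$ truncated to
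$k\le N$. Let $W_0=|A^{5/8}u_0|^2+|A^{1/8}u_1|^2$; the case $W_0=0$ is
trivial. The estimates above are uniform in $N$. The function
$$
d(t)=\lim_{\Lambda\to\infty}\ \sup_N\ \sup_{[0,t]}S^N_\Lambda
$$
is bounded on $[0,T]$, and \eqref{apriori} gives $d(t)\le C\int_0^td$. Hence
$d=0$: the tails are uniformly small. Since
$\sum_{k\le\Lambda}(x^N)^2$ is Lipschitz uniformly in $N$, the coefficients
$c^N$ are equicontinuous, and a subsequence converges uniformly. By the linear
equations \eqref{xy}, the part $k\le\Lambda$ of $(x^N,y^N)$ converges
uniformly in $L^2$, for each $\Lambda$. Since $u^N=u^N(0)+\int_0^t y^N$, it
follows that $(u^N,\dot u^N)$ converges in $C^0([0,T];\cH^s)$. The limit solves
\eqref{CP} and has constant energy.
\end{proof}

\begin{remark}
a) For data of size $\eps$, the theorem gives a time of existence of order
$\eps^{-4}$. On tori, this lower bound is due to Baldi and Haus (\cite{BH}),
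for data which are small in $\cH^{3/2}$ in dimension one and in $\cH^2$ in
higher dimension. Here $A$ is arbitrary and only the $\cH^{5/4}$ norm has to
be small. The correction $Q$ plays the role of their normal form.

b) When $\psi$ is affine, the last two terms of \eqref{id1} vanish and
$\psi E-\psi'Q$ is constant. Thus \eqref{id3} is an approximate version, for
general $m$, of a conservation law of Pohozaev's equation; for such laws see
\cite{Po}, \cite{BM}, \cite{BHMP}.
\end{remark}


\section{Nonuniqueness for $s<3/2$}

From now on we need a sufficient supply of eigenvalues.

\begin{assumption}\label{assA}
The operator $A$ has compact resolvent, and there is $C_0$ such that every
interval $[k,k+C_0]$, $k\ge0$, contains an eigenvalue of $A^{1/2}$.
\end{assumption}

This holds for the Dirichlet Laplacian on any bounded open set and for the
Laplacian on any closed manifold. Indeed, let $|\nabla\phi|=1$ on a small ball
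and let $\chi\neq0$ be a test function in this ball. Then $v=\chi\cos(k\phi)$
satisfies $|(A-k^2)v|\le Ck|v|$ for large $k$, so there is an eigenvalue of
$A$ within distance $Ck$ of $k^2$.

The construction takes place near a point of the set
\begin{equation}\label{O}
\cO=\big\{\sigma\ge0\ :\ \psi'(\sigma)\ne0,\ (\psi\psi'')'(\sigma)\ne0\big\}.
\end{equation}
For $m=1+\sigma$, one has $\psi\psi''=\frac34(1+\sigma)^{-3}$ and
$\cO=[0,\infty[$. In general, {\sl $\cO$ is not empty unless $m$ is constant}.
Indeed, if $\cO$ is empty, $(\psi\psi'')'$ vanishes on $\{\psi'\ne0\}$ and in
the interior of $\{\psi'=0\}$, hence everywhere. Since $\psi$ is positive and
bounded on $[0,\infty[$, the constant $\psi\psi''$ must be zero, and $\psi$
must be constant.

\begin{theorem}\label{thB}
Suppose that Assumption $\ref{assA}$ holds. Let $u_0^\flat$ and $u_1^\flat$ be
finite combinations of eigenvectors of $A$ such that
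$\sigma_*:=|A^{1/2}u_0^\flat|^2\in\cO$, and let $1\le s_0<3/2$. Then every
neighborhood of $(u_0^\flat,u_1^\flat)$ in $\cH^{s_0}$ contains data for which
\eqref{CP} has uncountably many solutions on $\RR$, with the following
properties.

i) They are solutions in $\cH^s$ for all $s<3/2$, and have constant energy.

ii) Each of them is the limit in these spaces, locally uniformly in time, of
solutions with finitely many modes.

iii) Two of them differ on every interval $[0,T]$, $T>0$.
\end{theorem}

By ii), the solution map defined on smooth data has no continuous extension
to $\cH^s$ when $s<3/2$, even with values in distributions. Thus well-posedness
cannot be restored by selecting one solution for each datum.

\medbreak
\noindent{\sl Choice of the data.}
Let $\ell_0$ be a large parameter. For $n\ge0$ we set
\begin{equation}\label{param}
\ell_{n+1}=\ell_n^2,\qquad \mu_n=\ell_n^8,\qquad t_n=\ell_n^{-5}.
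\end{equation}
Write $\psi_*=\psi(\sigma_*)$, $\psi'_*=\psi'(\sigma_*)$ and
$\varsigma=-\,\mathrm{sign}\,\psi'_*$. For $n\ge1$ choose eigenvalues
$k_n$, $\tilde k_n$ of $A^{1/2}$, and define $\eps_n$, by
\begin{equation}\label{freq}
k_n=e^{\ell_n}+O(1),\qquad \tilde k_n=k_n+\varsigma\mu_n+O(1),\qquad
\eps_n=\mu_n/k_n .
\end{equation}
We fix one eigenvector for each of them. The two corresponding modes
$(x_n,y_n)$ and $(\tilde x_n,\tilde y_n)$ form the {\sl level} $n$. Their
Wronskian is
\begin{equation}\label{L}
L_n=x_n\tilde y_n-\tilde x_ny_n,\qquad
\dot L_n=(k_n-\tilde k_n)(y_n\tilde y_n+c\,x_n\tilde x_n).
\end{equation}
The level $0$ consists of the modes of $(u_0^\flat,u_1^\flat)$. Their
frequencies are fixed, and smaller than $k_0:=e^{\ell_0}$.

In the sequel, constants may depend on $m$, $A$ and $(u_0^\flat,u_1^\flat)$,
but not on $\ell_0$, $n$ or $N$. We write $o(1)$ for quantities which tend to
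$0$ as $\ell_0\to\infty$, uniformly in $n$ and $N$. Note that for $n\ge1$
\begin{equation}\label{scales}
k_{n-1}+\mu_{n+1}\le k_n^{o(1)},\qquad
\mu_{n-1}t_n=o(1),\qquad \mu_nt_n=\ell_n^3 .
\end{equation}

We call {\sl admissible} a solution which is carried by the levels
$0,\dots,N$, for some $N$, whose data at level $0$ are
$(u_0^\flat,u_1^\flat)$, and such that at $t=0$, for $1\le n\le N$,
\begin{equation}\label{data}
x_n=\Big(\frac{4\psi_*\eps_n}{|\psi'_*|}\Big)^{1/2},\quad y_n=0,\quad
\tilde x_n-i\psi_*\tilde y_n=\eps_n^{1/4}\,\xi_n\,x_n,\quad |\xi_n|\le1 .
\end{equation}
The complex numbers $\xi_n$ are the only free parameters. We denote by
$\sigma_n$ and $E_n$ the quantities \eqref{split} with $\lambda=2k_n$. They
refer to the levels $\le n$ and $>n$ respectively.

\begin{lemma}\label{lembound}
Admissible solutions satisfy, for $0\le n<N$ and $|t|\le k_{n+1}^{1/2}$,
\begin{equation}\label{action}
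\psi(\sigma_n)E_n=\frac{4\eps_{n+1}}{|\psi'_*|}\,(1+o(1)).
\end{equation}
In particular, on $[0,1]$ the modes of level $n\ge1$ satisfy $e\le C\eps_n$,
and the sum of $ke$ over the levels $\le n$ is at most $C\mu_n$. On $[0,t_0]$,
$\sigma_n=\sigma_*+o(1)$.
\end{lemma}

\begin{proof}
With $\lambda=2k_n$, one has $|\dot\sigma|\le Ck_n$ and
$Q^\sharp\le C(k_n/k_{n+1})E$. Thus $F=\psi E-\psi'Q$ is equal to
$\psi E\,(1+o(1))$, and \eqref{action} holds at $t=0$. As long as
$F\le2F(0)$, \eqref{id3} gives $|\dot F|\le Ck_n^2\eps_{n+1}F$. Since
$k_n^2\eps_{n+1}k_{n+1}^{1/2}=o(1)$, \eqref{action} follows. It implies the
other statements, because the level $0$ moves by $O(t_0)$ on $[0,t_0]$.
\end{proof}

The next proposition is the core of the proof. Note that the two solutions
in it have the same data, except for the sign of $\tilde y_N$.

\begin{prop}\label{main}
There are $C$ and $c_0>0$ such that, for $\ell_0$ large enough and all
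$N\ge1$, one can choose $\xi_1,\dots,\xi_N$ with the following properties.
The corresponding admissible solution $U^N$ satisfies
\begin{equation}\label{stable}
\max_{[0,t_{n-1}]}|L_n|\le C\eps_n^{5/4},\qquad 1\le n\le N .
\end{equation}
The admissible solution $V^N$ obtained by changing $\xi_N$ to $\bar\xi_N$
satisfies
\begin{equation}\label{unstable}
\max_{[0,t_n]}|L_n|\ge c_0\,\eps_n,\qquad 1\le n\le N .
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem $\ref{thB}$, assuming Proposition $\ref{main}$]
For $\alpha<1$, the series $\sum k_n^\alpha\eps_n$ converges and its sum is
$o(1)$. We fix $\ell_0$ so large that all the data \eqref{data} lie in a closed
ball contained in the given neighborhood, and that $C\eps_1^{1/4}<c_0$. For
admissible solutions each mode is Lipschitz in time, uniformly in $N$, and
Lemma \ref{lembound} controls the tails on bounded intervals. Hence the set of
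admissible solutions is relatively compact in $C^0([-T,T];\cH^s)$, for all $T$
and all $s<3/2$. Its limit points satisfy i) and ii).

Extract a subsequence along which $U^N\to U$ and $V^N\to V$. Then $U$ and $V$
have the same data. They satisfy \eqref{stable} and \eqref{unstable}
respectively, for all $n$. Since $t_n\to0$, this proves iii).

Finally, let $r\in\,]C\eps_1^{5/4},c_0\eps_1[$. When the last parameter moves
on the segment from $\xi_N$ to $\bar\xi_N$, the solution remains admissible
and $\max_{[0,t_1]}|L_1|$ takes the value $r$. Passing to the limit along a
further subsequence, we obtain a solution with the same data as $U$, for which
this maximum is $r$. Different values of $r$ give different solutions.
\end{proof}

\begin{remark}
For these solutions, $\sum k\,(\log(2+k))^{-9}e$ is locally bounded in time.
They miss the space $\cH^{3/2}$ only by a power of a logarithm.
\end{remark}


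\section{The action of high frequencies on lower ones}

In this section we consider an admissible solution on $[0,1]$ and we fix
$n\in\{1,\dots,N\}$. The modes of level $\le n$ are called {\sl low}. We write
$$
\eps=\eps_{n+1},\qquad \sigma=\sigma_n,\qquad E=E_n,\qquad L=L_{n+1},
$$
with $E=L=0$ when $n=N$. By \eqref{L} and Lemma \ref{lembound},
\begin{equation}\label{Lbound}
|L|\le C\eps,\qquad |\dot L|\le C\mu_{n+1}\eps .
\end{equation}
Introduce
$$
J(t)=\int_0^tL^2\,\psi''(\sigma)\,\dot\sigma\,dt',\qquad
\beta=-\tfrac14\,\psi\,(\psi\psi'')' .
$$
Write $\psi'(\sigma)=\psi'(\sigma_{n-1})+O(\eps_n)$, and integrate by parts
the contribution of the second term to $J$. Since
$|\dot\sigma_{n-1}|\le C\mu_{n-1}$, we get
\begin{equation}\label{Jbound}
|J(t)|\le C\mu_{n-1}\int_0^tL^2\,dt'+C\eps_n\mu_{n+1}\eps^2 .
\end{equation}

The next result says that, up to errors much smaller than $\eps^2$, the low
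modes feel the other ones only through their initial energy and through $L^2$.

\begin{prop}\label{eff}
For each low mode there are functions $(\hat x,\hat y)$, equal to $(x,y)$ at
$t=0$ and to $(x,y)+O(\eps)(|x|+|y|)$ on $[0,1]$, such that
\begin{equation}\label{effeq}
\frac{d\hat x}{dt}=k\hat y,\qquad \frac{d\hat y}{dt}=-k\Psi^{-2}\hat x,
\end{equation}
up to errors $O(\eps^{9/4})(|\hat x|+|\hat y|)$. Here, with
$\hat\sigma=\sum_{\rm low}\hat x^2$,
\begin{equation}\label{Psi}
\Psi=\Psi_0(\hat\sigma)-\tfrac14(\psi^2\psi'')(\hat\sigma)\,L^2
+\tfrac14(\psi\psi')(\hat\sigma)\,J .
\end{equation}
The function $\Psi_0$ is determined by $E(0)$ and $\sigma(0)$, and
$\Psi_0-\psi$ is $O(\eps)$ together with its derivatives. Moreover
\begin{align}
\dot\Psi&=2\Theta\sum_{\rm low}k\hat x\hat y-2\chi+O(\eps^{9/4}),
\qquad |\chi|+|\dot\chi|\le C\mu_{n+1}^2\eps^2,\label{dPsi}\\
\Theta&=\Psi_0'(\hat\sigma)+\beta(\hat\sigma)L^2
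+\tfrac14(\psi\psi')'(\hat\sigma)\,J .\label{Theta}
\end{align}
All these functions depend continuously on $\xi_1,\dots,\xi_N$.
\end{prop}

\begin{proof}
If $n=N$, take $(\hat x,\hat y)=(x,y)$, $\Psi_0=\psi$ and $\chi=0$. Suppose
that $n<N$. We write $O_*(\eps^p)$ for $O(k_n^C\eps^p)$. By \eqref{scales},
$O_*(\eps^{5/2})$ is $O(\eps^{9/4})$. A function $h$ is {\sl slow} if $h$ and
$\dot h$ are $O_*(1)$. We write $f\approx g$ if
$$
\int_0^t(f-g)\,dt'=O_*(\eps^{5/2})\quad\text{on }[0,1].
$$
By integration by parts, this relation is preserved under multiplication by a
slow function. Smooth functions of $\sigma$ are slow, and so is $\dot\sigma$.
Since $c=m(\sigma)+O(\eps)$, the function
$\ddot\sigma=2\sum_{\rm low}k^2(y^2-cx^2)$ is the sum of a slow function and of
$O_*(\eps)$.

\medbreak
{\bf a)} We first compute the average of $X^2$. Let $X$, $Y$ be as in
\eqref{split}, and let $X_1$, $Y_1$, $P_1$ be the sums of $x^2$, $y^2$, $xy$
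over the level $n+1$ alone. Then $X-X_1$ and $Y-Y_1$ are $O(\eps^3)$, and
$$
X_1Y_1-P_1^2=L^2,\qquad Y_1=E-mX_1+O(\eps^2).
$$
With $K=k_{n+1}$, one has $1/K\le\eps$, $\tilde k_{n+1}=K(1+O(\eps))$, and
$$
K^{-1}\dot X_1=2P_1+O(\eps^2),\qquad K^{-1}\dot P_1=Y_1-mX_1+O(\eps^2).
$$
Since $\dot E=(c-m)\dot\sigma=O_*(\eps)$, it follows that
$$
\begin{aligned}
K^{-1}\frac{d}{dt}(X_1P_1)&=3EX-4mX^2-2L^2+O(\eps^3),\\
K^{-1}\frac{d}{dt}(EP_1)&=E^2-2mEX+O_*(\eps^3).
\end{aligned}
$$
The left hand sides are $\approx0$. Setting $w=\psi(\sigma)E$, we obtain
\begin{equation}\label{X2}
X^2\approx\frac{3w^2}{8m}-\frac{L^2}{2m}.
\end{equation}

\medbreak
{\bf b)} Next we compute $w$. Let $G$ be the sum of $x^2/(2k^2)$ over the
levels $>n$. Then $\dot G=\sum xy/k$ and
$$
G=O(\eps^3),\qquad \dot G=O(\eps^2),\qquad \dot G(0)=O(\eps^{5/2}),\qquad
\ddot G=Y-cX,
$$
where the third estimate comes from \eqref{data}. In particular
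$\dot G\approx0$. By the remark on $\ddot\sigma$ above,
$$
\int_0^t\psi'\dot\sigma\,\ddot G\,dt'=\psi'\dot\sigma\,\dot G+O_*(\eps^{5/2}).
$$
We integrate \eqref{id2}. This shows first that $w=w_0+O_*(\eps^2)$, where
$w_0=w(0)$. Then \eqref{X2} and the identity $\psi\Gamma/m=-\psi''$ give
\begin{equation}\label{w}
w=w_1(\sigma)+\tfrac12J+\psi'\dot\sigma\,\dot G+O_*(\eps^{5/2}),
\end{equation}
where $w_1(\sigma)=w_0-\frac38w_0^2\big(\psi'(\sigma)-\psi'(\sigma(0))\big)$.

\medbreak
{\bf c)} Substitute \eqref{X2} and \eqref{w} in \eqref{id1}, using
$m'/(2m)=-\psi'/\psi$. With $B=(\psi'/\psi)\dot G$, we find that
$c\approx\hat c+\dot B$, where
$$
\hat c=m_0(\sigma)+\frac{\psi''}{2\psi}L^2-\frac{\psi'}{2\psi^2}J,\qquad
m_0=m-\frac{\psi'}{\psi^2}\,w_1+\frac{3\Gamma}{8m}\,w_0^2 .
$$
Define $R$ by $\ddot R=c-\hat c$ and $R(0)=\dot R(0)=0$. Since $B\approx0$,
$B=O(\eps^2)$ and $B(0)=O(\eps^{5/2})$, one has
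$$
R=O_*(\eps^{5/2}),\qquad \dot R=O(\eps^2).
$$
For a low mode we set
$$
\hat x=(1+k^2R)\,x,\qquad \hat y=(1-k^2R)\,y+k\dot R\,x .
$$
Then \eqref{xy} gives
$$
\frac{d\hat x}{dt}=k\hat y+2k^3Ry,\qquad
\frac{d\hat y}{dt}=-k\hat c\,x+k^3Rc\,x .
$$
Let $\Psi_0=m_0^{-1/2}$. Since $L^2$ and $J$ are $O_*(\eps^2)$ and
$\hat\sigma=\sigma+O_*(\eps^{5/2})$, the function \eqref{Psi} satisfies
$\Psi=\hat c^{-1/2}+O_*(\eps^{5/2})$. This proves \eqref{effeq}.

\medbreak
{\bf d)} It remains to differentiate \eqref{Psi}. Up to $O_*(\eps^{5/2})$, the
derivatives of $\hat\sigma$ and $J$ are $2\sum k\hat x\hat y$ and
$2\psi''(\hat\sigma)L^2\sum k\hat x\hat y$. This produces the term in $\Theta$,
because
$$
-\tfrac14(\psi^2\psi'')'+\tfrac14\psi\psi'\psi''=\beta .
$$
The remaining term is $-\frac12\psi^2\psi''L\dot L$. By \eqref{L}, it is equal
to $-2\chi+O_*(\eps^3)$, with
$$
\chi=\tfrac14(\psi^2\psi'')(\hat\sigma)\,(k_{n+1}-\tilde k_{n+1})\,L\,N_1,
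\qquad N_1=y_{n+1}\tilde y_{n+1}+m(\sigma)x_{n+1}\tilde x_{n+1}.
$$
The equations \eqref{xy} give
$|\dot N_1|\le C\big(|k_{n+1}-\tilde k_{n+1}|+K|c-m|+|\dot\sigma|\big)\eps
\le C\mu_{n+1}\eps$, and the bounds for $\chi$ follow.
\end{proof}


\section{A chain of Hadamard instabilities}

We now prove Proposition \ref{main}. We keep the notations of Section 4, and
write
$$
k=k_n,\qquad \mu=\mu_n,\qquad g=\tilde k_n-k_n,\qquad \eta=\eps_{n+1}^2 .
$$
A quantity is {\sl negligible} if it is $O(k^C\eta^{9/8})$. It is then smaller
than $\eta$ times any given negative power of $k$. We work in the interval
$[0,t_0]$, where $\Psi=\psi_*+o(1)$ and $\Theta=\psi'_*+o(1)$.

\medbreak
\noindent{\sl The equations of one level.}
Define a new time by $d\tau=dt/\Psi$, $\tau(0)=0$. Let $a$ and $b$ be the
values of $z=\Psi^{-1/2}\hat x-i\Psi^{1/2}\hat y$ for the modes of frequency
$k_n$ and $\tilde k_n$. Since $\mathrm{Im}\,z^2=-2\hat x\hat y$, \eqref{effeq}
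and \eqref{dPsi} give, with negligible relative errors,
$$
\D_\tau a=ika+q\bar a,\qquad \D_\tau b=i\tilde k_nb+q\bar b,\qquad
q=\frac\Theta2\,\mathrm{Im}\,(ka^2+\tilde k_nb^2)+q_1 .
$$
Here $q_1=\chi-\Theta\sum l\,\hat x_l\hat y_l$, the sum being over the modes
of level $<n$. Suppose that $\xi_n\ne0$, so that $b$ does not vanish, and set
$$
a=\sqrt I\,e^{i\varphi},\qquad b/a=\rho\,e^{i\vartheta},\qquad
P=\tfrac12\Theta kI .
$$
Up to negligible errors,
\begin{equation}\label{polar}
\begin{gathered}
\D_\tau\log a=ik+q\,e^{-2i\varphi},\qquad
\D_\tau\log(b/a)=ig+q\,e^{-2i\varphi}(e^{-2i\vartheta}-1),\\
q=P\sin2\varphi+(\tilde k_n/k)P\rho^2\sin(2\varphi+2\vartheta)+q_1 .
\end{gathered}
\end{equation}
By \eqref{action} at the rank $n-1$,
$I(1+\rho^2)=4\eps_n|\psi'_*|^{-1}(1+o(1))$. We only consider times when
$\rho\le1$. Then $I$ is comparable to $\eps_n$, and
\begin{equation}\label{PL}
P=-2\varsigma\mu\,\big(1+o(1)+O(\rho^2)\big),\qquad
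|L_n|=I\rho\,\big(|\sin\vartheta|+o(1)\big).
\end{equation}

We average with respect to $\varphi$. Let
$Z=(\log I,\varphi,\log\rho,\vartheta)$ and $p=(\Theta,q_1)$. The system
\eqref{polar} reads $\D_\tau Z=(0,k,0,0)+f(Z,p)$, where $f$ is a trigonometric
polynomial in $\varphi$. By \eqref{scales}, Lemma \ref{lembound} and
Proposition \ref{eff}, the quantities $p$, $\D_\tau p$, $f$ and the derivatives
of $f$ are bounded by $k^{o(1)}$. Write $f=\langle f\rangle+\D_\varphi F$, where
$\langle f\rangle$ is the mean in $\varphi$ and $F$ has mean zero, and let
$$
\bar Z=Z-k^{-1}F(Z,p)=(\log\bar I,\bar\varphi,\log\bar\rho,\bar\vartheta),
\qquad \bar P=\tfrac12\Theta k\bar I .
$$
From here on, bars refer to these corrected real variables. Up to negligible
errors,
$$
\D_\tau\bar Z=(0,k,0,0)+\langle f\rangle(Z,p)
-k^{-1}\big(\D_ZF\cdot f+\D_pF\cdot\D_\tau p\big).
$$
The mean of $e^{-2i\varphi}\sin2\varphi$ is $-i/2$, and $q_1$ does not
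contribute to $\langle f\rangle$. Hence, still up to negligible errors,
\begin{equation}\label{aver}
\D_\tau\bar Z=\Big(0,\ k-\frac{\bar P}2,\ -\frac{\bar P}2\sin2\bar\vartheta,\
g+\bar P\sin^2\bar\vartheta\Big)+r(Z,p,\D_\tau p),
\end{equation}
where the function $r$ and its first derivatives are
$O(\mu\rho^2+k^{-1+o(1)})$.

Let $\vartheta_*=-\varsigma\pi/4$ and $\upsilon=\bar\vartheta-\vartheta_*$. By
\eqref{PL}, the last two equations imply
\begin{equation}\label{hyp}
\begin{aligned}
\D_\tau\upsilon&=\mu\big(\sin2\upsilon+o(1)+O(\rho^2)\big),\\
\D_\tau\log\bar\rho&=-\mu\big(\cos2\upsilon+o(1)+O(\rho^2)\big).
\end{aligned}
\end{equation}
Thus $\upsilon=0$ is the stable direction and $\upsilon=\pm\pi/2$ is the
unstable one. If $|\xi_n|=1$, then initially
$\rho=\eps_n^{1/4}(1+o(1))$ and $\bar\vartheta=\arg\xi_n+o(1)$. We say that the
level $n$ is {\sl quiet} as long as $|\upsilon|<1/10$. During this time
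$\bar\rho$ decreases, so that
\begin{equation}\label{quiet}
\rho\le2\eps_n^{1/4}.
\end{equation}

\begin{lemma}\label{lemU}
There are $\theta_1,\dots,\theta_N\in[-\frac1{20},\frac1{20}]$ such that, for
$\xi_n=e^{i(\vartheta_*+\theta_n)}$, each level $n$ is quiet for
$t\in[0,t_{n-1}]$.
\end{lemma}

\begin{proof}
Let $h_n(\theta_1,\dots,\theta_N)$ be the value of $\upsilon$, for the level
$n$, at the first time when $|\upsilon|=1/10$, or at $t=t_{n-1}$ if this comes
first. By \eqref{hyp} and \eqref{quiet}, $\upsilon\,\D_\tau\upsilon>0$ when
$1/30\le|\upsilon|\le1/10$. Therefore the exit is transversal, $h_n$ is
continuous on the cube, and $\pm h_n>0$ on the face $\theta_n=\pm1/20$. By the
Poincar\'e--Miranda theorem (see \cite{Ku}), continuous functions with these
signs on the faces of a cube have a common zero.
\end{proof}

We take for $U^N$ the solution given by this lemma. The estimate
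\eqref{stable} follows from \eqref{PL} and \eqref{quiet}.

\begin{lemma}\label{lemgrow}
Consider an admissible solution with $|\xi_n|=1$. Suppose that the level $n$
is initially quiet and ceases to be so at a time $\tau_1\le3\ell_n^2/\mu$, or
that $|\upsilon(0)|$ is within $1/10$ of $\pi/2$. Then
$\max_{[0,t_n]}|L_n|\ge c_0\eps_n$, where $c_0>0$ is independent of $n$, $N$
and $\ell_0$.
\end{lemma}

\begin{proof}
Fix $\rho_0>0$ so small that the error terms inside the brackets in
\eqref{hyp} are less than $1/10$ when $\rho\le\rho_0$. In the first case,
$|\upsilon|$ increases and comes within $1/10$ of $\pi/2$ at a time
$\tau_1+O(1/\mu)$. At this time
$e^{-C\ell_n^2}\le\rho\le C\eps_n^{1/4}$. In the second case the same holds at
$\tau=0$. From then on, as long as $\rho\le\rho_0$, $|\upsilon|$ stays within
$1/10$ of $\pi/2$ and $\D_\tau\log\bar\rho\ge\mu/2$. Hence $\rho$ reaches
$\rho_0$ at a time $t\le C\ell_n^2/\mu<t_n$. At this time
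$|\sin\vartheta|\ge1/2$, and we conclude by \eqref{PL}.
\end{proof}

\medbreak
\noindent{\sl Transmission of the instability.}
For $V^N$, the level $N$ starts with $\upsilon=\varsigma\pi/2-\theta_N+o(1)$.
By Lemma \ref{lemgrow}, \eqref{unstable} holds for $n=N$. The levels $n<N$ are
initially quiet. Therefore Proposition \ref{main} follows by descending
induction from Lemma \ref{lemgrow} and the next statement.

\begin{prop}\label{trans}
Let $1\le n<N$, and suppose that $V^N$ satisfies \eqref{unstable} at the rank
$n+1$. Then the level $n$ of $V^N$ ceases to be quiet before the time
$\tau_*=3\ell_n^2/\mu$.
\end{prop}

\begin{proof}
Suppose on the contrary that it is quiet on $[0,\tau_*]$. We compare $U=U^N$
and $V=V^N$ at equal values of their respective times $\tau\in[0,\tau_*]$, and
denote by $\delta$ the value for $V$ minus the value for $U$. For both
solutions these times correspond to $t\le t_n$, and \eqref{quiet} holds.

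The two solutions have the same low data and the same $E_n(0)$, since the sign
of $\tilde y_N$ does not affect the energy. Hence they have the same function
$\Psi_0$, and $\delta Z(0)$ is negligible. For $U$, the quantities $L^2$ and
$J$ are negligible, by \eqref{stable} at the rank $n+1$. Below, $L$ and $J$
refer to $V$, and
$$
D(\tau)=\int_0^\tau L^2\,d\tau' .
$$

\medbreak
{\bf a)} Write
$\bar P_U\,\delta(\sin^2\bar\vartheta)=\nu(\tau)\,\delta\bar\vartheta$. Since
both solutions are quiet, \eqref{PL} and the mean value theorem give
$\mu\le\nu\le3\mu$. We set
$$
\omega(\tau)=\exp\int_0^\tau\nu\,d\tau',\qquad
\|h\|=\sup_{[0,\tau_*]}\frac{|h|}{\omega},\qquad
\cR(\tau)=\eps_n^{2/5}\big(\eta+\|\delta Z\|\big)\,\omega(\tau).
$$
The function $\cR$ is increasing and dominates the negligible terms. By
\eqref{Jbound},
\begin{equation}\label{J2}
|J|\le C\mu_{n-1}D+\cR .
\end{equation}

\medbreak
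{\bf b)} We estimate the reaction of the levels $<n$. Up to negligible errors,
a mode of frequency $l$ in these levels satisfies
$\D_\tau\hat x=l\Psi\hat y$, $\D_\tau\hat y=-l\hat x/\Psi$. Consider this linear
system with the coefficient $\Psi$ of $U$, and let $\psi_1=\psi(\sigma_{n-1})$.
Since $|\Psi-\psi_1|\le C\eps_n$, the logarithmic derivative of the form
$\hat x^2/\psi_1+\psi_1\hat y^2$ is $O(\mu_{n-1}+l\eps_n)=O(\mu_{n-1})$. As
$\mu_{n-1}\tau_*=o(1)$, the propagator is bounded on $[0,\tau_*]$. By Duhamel's
formula, up to negligible terms,
\begin{equation}\label{lowdiff}
|\delta\hat x|+|\delta\hat y|\le C\,l\,\sup\big(|\hat x|+|\hat y|\big)
\int_0^\tau|\delta\Psi|\,d\tau' .
\end{equation}
The contribution of the level $n$ to $\hat\sigma$ is
$\Psi\big((\mathrm{Re}\,a)^2+(\mathrm{Re}\,b)^2\big)$. Thus Lemma
\ref{lembound} and \eqref{lowdiff} give
$$
|\delta\hat\sigma|\le C\mu_{n-1}\int_0^\tau|\delta\Psi|\,d\tau'
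+C\eps_n|\delta\Psi|+C\cR .
$$
On the other hand, \eqref{Psi} and \eqref{J2} give
$$
|\delta\Psi|\le C\big(|\delta\hat\sigma|+L^2+\mu_{n-1}D+\cR\big).
$$
Combining these inequalities, and using $\mu_{n-1}\tau_*=o(1)$ again, we get
\begin{equation}\label{dsig}
\int_0^\tau|\delta\Psi|\,d\tau'\le C(D+\tau\cR),\qquad
|\delta\hat\sigma|\le C(\mu_{n-1}D+\cR).
\end{equation}
By \eqref{Theta}, it follows that
\begin{equation}\label{dTheta}
\delta\Theta=\big(\beta(\sigma_*)+o(1)\big)L^2+O(\mu_{n-1}D+\cR).
\end{equation}

We also need a rough bound for $\delta p$ and $\delta\D_\tau p$. Up to
negligible terms, $p$ and $\D_\tau p$ are functions of $\Psi$, $\hat\sigma$,
$Z$, of the modes of level $<n$, and of $L^2$, $J$, $\chi$ and their first
derivatives, with Lipschitz constants $k^{o(1)}$. The variables of the last
group are bounded by $k^{o(1)}\eta$. Hence \eqref{lowdiff} and \eqref{dsig}
imply
$$
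|\delta p|+|\delta\D_\tau p|\le k^{o(1)}\big(\eta+\|\delta Z\|\big)\,\omega .
$$
Since $\mu\rho^2\le k^{o(1)}\eps_n^{1/2}$ by \eqref{quiet}, we conclude that
\begin{equation}\label{dr}
|\delta r|+|\delta\bar Z-\delta Z|\le\cR .
\end{equation}

\medbreak
{\bf c)} We subtract the equations \eqref{aver} for $U$ and $V$. By
\eqref{dr}, the first one gives $\delta\log\bar I=O(\cR)$, and therefore
$$
\delta\bar P=\tfrac12k\bar I_V\,\delta\Theta+O(\mu\cR).
$$
The last one reads
$\D_\tau\delta\bar\vartheta=\nu\,\delta\bar\vartheta
+\sin^2\bar\vartheta_V\,\delta\bar P+O(\cR)$. With \eqref{dTheta}, this yields
\begin{equation}\label{key}
\frac{\delta\bar\vartheta(\tau)}{\omega(\tau)}
=\int_0^\tau\frac{\kappa}{\omega}
\Big(\big(\beta(\sigma_*)+o(1)\big)L^2+O(\mu_{n-1}D)\Big)d\tau'
+O\Big(\frac{\mu\cR}{\omega}\Big),
\end{equation}
where $\kappa=\frac12k\bar I_V\sin^2\bar\vartheta_V$ lies between two positive
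constant multiples of $\mu$.

Since $L^2+\mu_{n-1}D\le C\eta$, we have
$$
\|\delta\bar P\|+\|\delta\bar\vartheta\|
\le C\mu\big(\eta+\eps_n^{2/5}\|\delta Z\|\big).
$$
The second and third equations of \eqref{aver}, with \eqref{dr}, then give
$\|\delta Z\|\le C\mu^2(\eta+\eps_n^{2/5}\|\delta Z\|)$. Hence
$\|\delta Z\|\le C\mu^2\eta$, and the last term in \eqref{key} is
$O(\eps_n^{1/3}\eta)$.

\medbreak
{\bf d)} We now use the sign of $L^2$. Since $\nu\ge\mu$, Fubini's theorem
gives
$$
\int_0^{\tau_*}\frac D\omega\,d\tau\le
\frac1\mu\int_0^{\tau_*}\frac{L^2}\omega\,d\tau .
$$
We have $\mu_{n-1}=o(\mu)$, and $\beta(\sigma_*)\ne0$ because
$\sigma_*\in\cO$. Thus \eqref{key} implies, with a constant $c_1>0$,
\begin{equation}\label{lower}
\frac{|\delta\bar\vartheta(\tau_*)|}{\omega(\tau_*)}\ge
c_1\mu\int_0^{\tau_*}\frac{L^2}{\omega}\,d\tau-C\eps_n^{1/3}\eta .
\end{equation}
By assumption and \eqref{Lbound}, $L^2\ge c_0^2\eta/4$ on an interval of length
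$1/(C\mu_{n+1})$ contained in $\{t\le2t_{n+1}\}$. On this interval
$\omega\le2$, because $\mu t_{n+1}=o(1)$. Therefore the right hand side of
\eqref{lower} is at least $\eta/\mu_{n+1}$ when $\ell_0$ is large. Finally,
$$
\frac{\eta}{\mu_{n+1}}=\frac{\mu_{n+1}}{k_{n+1}^2}\ge e^{-2\ell_n^2},\qquad
\omega(\tau_*)\ge e^{3\ell_n^2}.
$$
Hence $|\delta\bar\vartheta(\tau_*)|\ge e^{\ell_n^2}$. This is impossible, since
$|\delta\bar\vartheta|\le1/5$ when both solutions are quiet.
\end{proof}

This completes the proof of Proposition \ref{main}, and hence of Theorem
\ref{thB}.

\begin{remark}
The two conditions in \eqref{O} play different roles. The condition
$\psi'\ne0$ makes each level unstable, and the condition $(\psi\psi'')'\ne0$
makes it sensitive to the next level. The second one fails identically for
Pohozaev's nonlinearity, for which the argument gives no information about
uniqueness.
\end{remark}


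\end{document}
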